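\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\B}[1]{\mathbb{#1}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\on}{\operatorname}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\newcommand{\qlbar}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\Gm}{\Gamma}
\newcommand{\gm}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\E}{\mathcal{E}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Par}{\operatorname{Par}}
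\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\cc}{\operatorname{cc}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Endoscopic decomposition of all Fargues--Scholze $L$-packets]
{Endoscopic decomposition of all Fargues--Scholze $L$-packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kazhdan and Varshavsky decomposed the Fargues--Scholze $L$-packets with elliptic parameter, over a $p$-adic field, into endoscopic pieces. We construct such a decomposition for every semisimple $L$-parameter of every connected reductive group over every non-archimedean local field. This proves the conjecture stated in their paper. It also gives Arthur's endoscopic decomposition of the space of virtual characters in positive characteristic.

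The main tool is a Lefschetz formula for Hecke operators on $\Bun_G$ which holds at all strongly regular elements, elliptic or not.
\end{abstract}
\maketitle
\tableofcontents

\section*{Formulation of results}

\begin{Emp}
{\bf Notation.}
(a) Throughout, $F$ is a non-archimedean local field of {\em arbitrary} characteristic, with residue field $\B{F}_q$ of characteristic $p$, absolute Galois group $\Gm$ and Weil group $W_F$. We fix a prime $\ell\neq p$ and identify $\qlbar$ with $\B{C}$. This also fixes $\sqrt q\in\qlbar$.

\smallskip

(b) Let $G$ be a connected reductive $F$-group with $L$-group ${}^LG=\wh{G}\rtimes W_F$. For a Levi subgroup $M\subseteq G$ we put $W(M):=N_{G(F)}(M)/M(F)$, and write $d(M)=\dim Z(\wh{M})^{\Gm}$ for the split rank of the center of $M$.

\smallskip

(c) We write $\Theta(G)$ for the $\B{C}$-span of the characters of irreducible smooth representations of $G(F)$. Normalized parabolic induction and restriction give maps $i_M:\Theta(M)\to\Theta(G)$ and $r_P:\Theta(G)\to\Theta(M)$. Put $\Theta_{\ind}(G):=\sum_{M\neq G}i_M\Theta(M)$.
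\end{Emp}

\begin{Emp}
{\bf Fargues--Scholze $L$-packets.}
The correspondence $\pi\mapsto\varphi_\pi$ of \cite{FS} gives a grading $\Theta(G)=\bigoplus_\varphi\Theta_\varphi$ by conjugacy classes of semisimple $L$-parameters $\varphi:W_F\to{}^LG$. The groups
\[
S_\varphi:=Z_{\wh{G}}(\varphi)\quad\text{and}\quad\ov{S}_\varphi:=S_\varphi/Z(\wh{G})^\Gm
\]
are reductive, and $\varphi$ is called {\em elliptic} if $\ov{S}_\varphi$ is finite. Let $\C{O}_\varphi$ be the algebra of regular class functions on $\ov{S}_\varphi$.
\end{Emp}

\begin{Emp}\label{E:data}
{\bf Endoscopic data.}
(a) An {\em endoscopic datum} for $G$ is a pair $\E=(s,\C{H})$, where $s\in\wh{G}$ is semisimple and $\C{H}$ is an open subgroup of $Z_{{}^LG}(s)$ which is an extension of $W_F$ by $\wh{H}:=Z_{\wh{G}}(s)^0$. Put
\[
Z_\E:=Z_{\wh{G}}(\C{H})^0\cdot Z(\wh{G})^\Gm.
\]
A datum is {\em equivalent} to $\E$ if it is $\wh{G}$-conjugate to a datum $(sz,\C{H})$ with $z\in Z_\E$. We call $\E$ {\em elliptic} if $Z_\E=Z(\wh{G})^\Gm$. These are the notions of \cite[1.5]{KV}, with the outer action of $\Gm$ on $\wh{H}$ recorded by $\C{H}$. The definition of {\em $\E$-stable} virtual characters is recalled in Section~\ref{E:stable}.

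\smallskip

(b) A semisimple $\ka\in S_\varphi$ defines the datum $\E_{\varphi,\ka}:=(\ka,Z_{\wh{G}}(\ka)^0\cdot\varphi(W_F))$. Write $\ka\approx\ka'$ if $\E_{\varphi,\ka}$ and $\E_{\varphi,\ka'}$ are equivalent and the conjugating element can be taken in $S_\varphi$. Let $X_\varphi$ be the set of classes $[\ka]$ for this relation. For elliptic $\varphi$ it is the set of conjugacy classes of $\ov{S}_\varphi$.
\end{Emp}

\begin{Emp}\label{E:ellchar}
{\bf Elliptic virtual characters.}
(a) Let $\Theta^t_\el(G)$ be the space of tempered virtual characters whose weak Jacquet modules along all proper parabolic subgroups vanish (see Section~\ref{E:exp}). Let $\Theta_\el(G)$ be the span of its twists by positive characters of $G(F)$. If $\on{char}F=0$, then $\Theta^t_\el(G)$ is the span of the elliptic tempered characters of \cite{Ar1}, by a theorem of Herb \cite{Hb}.

\smallskip

(b) Put $\Theta^d(G):=\sum_{d(M)=d}i_M\Theta_\el(M)$. For an endoscopic datum $\E$, let $\Theta_\E(G)$ be the space of $\E$-stable elements of $\Theta^{\dim Z_\E}(G)$.
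\end{Emp}

\begin{Emp}\label{E:can}
{\bf The canonical pieces.}
(a) Using the spectral action, we will make $\Theta^\el_\varphi(G):=\Theta_\varphi\cap\Theta_\el(G)$ into an $\C{O}_\varphi$-module. For a semisimple $\ka\in S_\varphi$, let $\Theta^\el_{\varphi,\ka}(G)$ be its generalized eigenspace for the character $h\mapsto h(\ka)$.

\smallskip

(b) Consider a triple $(M,\psi,\ka_M)$, where $M$ is a Levi subgroup, $\psi:W_F\to{}^LM\subseteq{}^LG$ is a semisimple parameter and $\ka_M\in Z_{\wh{M}}(\psi)$ is semisimple. We say that it {\em lies over} $(\varphi,[\ka])$ if, for generic $z\in (Z(\wh{M})^\Gm)^0$, the pair $(\psi,\ka_Mz)$ is $\wh{G}$-conjugate to a pair $(\varphi,\ka')$ with $\ka'\approx\ka$. Define
\[
\Theta_{\varphi,[\ka]}:=\sum_{(M,\psi,\ka_M)\text{ over }(\varphi,[\ka])}i_M\Theta^\el_{\psi,\ka_M}(M).
\]
\end{Emp}

Here is our main result.

\begin{Thm}\label{T:main}
For every non-archimedean local field $F$, every connected reductive group $G$ over $F$ and every semisimple $L$-parameter $\varphi$, we have
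\[
\Theta_\varphi=\bigoplus_{[\ka]\in X_\varphi}\Theta_{\varphi,[\ka]}
\qquad\text{and}\qquad
\Theta_{\varphi,[\ka]}\subseteq\Theta_{\E_{\varphi,\ka}}(G).
\]
In particular, the $[\ka]$-component of every $f\in\Theta_\varphi$ is an $\E_{\varphi,\ka}$-stable generalized function.
\end{Thm}

\begin{Cor}\label{C:main}
(a) With $\E$ running over the equivalence classes of endoscopic data,
\[
\Theta(G)=\bigoplus_\E\Theta_\E(G),\qquad\text{and}\qquad
\Theta_\varphi=\bigoplus_\E(\Theta_\E(G)\cap\Theta_\varphi)\quad\text{for every }\varphi.
\]

(b) Let $\E=(s,\C{H})$, and let $f\in\Theta(G)$ be $\E$-stable. Then the component of $f$ in each $\Theta_{\varphi,[\ka]}$ is $\E$-stable. Moreover, the parameter of every irreducible representation occurring in $f$ is conjugate to one with values in $\C{H}$.

\smallskip

(c) An element of $\Theta_\el(G)$ which is $\E$-stable on the elliptic set is $\E$-stable.
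\end{Cor}

\begin{Emp}
{\bf Relation to earlier work.}
(a) Let $\on{char}F=0$ and let $\varphi$ be elliptic. Then only $M=G$ contributes, $\Theta_{\varphi,[\ka]}$ is the image of the idempotent $1_{[\ka]}\in\C{O}_\varphi$, and Theorem~\ref{T:main} becomes the main theorem of Kazhdan and Varshavsky \cite[Theorem~0.6]{KV}. Its case $\ka=1$ is due to Fu \cite{Fu}.

\smallskip

(b) For $\on{char}F=0$, Hansen \cite{Ha} proved that the excursion operators lie in the very stable Bernstein center. In particular, the projections onto the $\Theta_\varphi$ preserve stability. Corollary~\ref{C:main}(b) extends this last statement to all $\E$ and all $F$.

\smallskip

(c) For $\on{char}F=0$, Corollary~\ref{C:main}(c) and the first decomposition in Corollary~\ref{C:main}(a) come from the work of Arthur \cite{Ar2}, which uses the global trace formula; see \cite[Section~6 and Appendix~A]{KV}. The summands of \cite{KV} are contained in ours, so the two decompositions agree. We do not use \cite{Ar2}. The second decomposition in Corollary~\ref{C:main}(a) is the conjecture stated in \cite[0.9(c)]{KV}.
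\end{Emp}

\begin{Emp}
{\bf Remark.} In characteristic zero, the transfer of a stable virtual character from the endoscopic group of $\E$ is an $\E$-stable virtual character. By Corollary~\ref{C:main}(b), the parameters of all its constituents therefore factor through $\C{H}$. The endoscopic character identities predict more, namely that these parameters come from the Fargues--Scholze parameters on the endoscopic group. We do not prove this, and we do not determine the dimensions of the $\Theta_{\varphi,[\ka]}$.
\end{Emp}

\begin{Emp}
{\bf Outline of the argument.} The proofs in \cite{Fu,KV,Ha} rest on the formula of Hansen--Kaletha--Weinstein \cite{HKW}, which computes Hecke operators on the elliptic set. We follow their plan, with two additions.

The first is the action of $\C{O}_\varphi$ for non-elliptic $\varphi$. It is built from traces of endomorphisms of Hecke operators.

The second is a version of the formula of \cite{HKW} for an arbitrary maximal torus $T$. It involves unknown local terms indexed by the infinite set $B(T)$, so it no longer computes a Hecke operator. However, these terms cancel against a class function which vanishes on a connected component of $\wh{T}^\Gm/Z(\wh{G})^\Gm$. Only finitely many such components occur, up to conjugacy. Hence one combination of Hecke operators removes the unwanted Fourier coefficients on all tori at once.
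\end{Emp}

\begin{Emp}
{\bf Plan of the paper.} Section~\ref{S:stab} collects what we need about $\E$-stability. Section~\ref{S:main} deduces Theorem~\ref{T:main} and Corollary~\ref{C:main} from Propositions~\ref{P:act}, \ref{P:lef}, \ref{P:emb} and \ref{P:ell}, which are proven in Sections~\ref{S:act}--\ref{S:ell} in this order. In positive characteristic we also need the local integrability of characters as a tool. A proof is included in Appendix~\ref{S:int}.
\end{Emp}

\section{$\E$-stability}\label{S:stab}

\begin{Emp}\label{E:tori}
{\bf Maximal tori.} Let $T\subseteq G$ be a maximal torus over $F$.

\smallskip

(a) There is a canonical conjugacy class of embeddings $\wh{T}\hookrightarrow\wh{G}$, which we call {\em admissible}. Given one, let $\C{T}\subseteq{}^LG$ be the group of elements which normalize $\wh{T}$ and act on it as their image in $W_F$ does. It is an extension of $W_F$ by $\wh{T}$, and $Z_{\wh{G}}(\C{T})=\wh{T}^\Gm$.

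\smallskip

(b) Put $D_T:=\wh{T}^\Gm/Z(\wh{G})^\Gm$ and $A_T:=\on{Ker}[H^1(F,T)\to H^1(F,G)]$. By results of Kottwitz (see \cite{Ko} for arbitrary $F$),
\[
A_T=X^*(D_T)_{\on{tor}}\subseteq X^*(D_T)\subseteq X^*(\wh{T}^\Gm)=X_*(T)_\Gm=B(T).
\]
So the dual group $A_T^\vee$ is $\pi_0(D_T)$. We write $D_{T,\chi}$ for the component given by $\chi\in A_T^\vee$. The group $D_T$ is finite when $T$ is elliptic.

\smallskip

(c) We fix the sign of the isomorphism $X_*(T)_\Gm\simeq B(T)$ by asking that the Hecke operator on $\Bun_T$ attached to $\nu\in X_*(T)$ satisfy $(T_\nu A)_\la=A_{\la+\nu}$. The other sign would replace $s$ by $s^{-1}$ in the definition of $\E$-stability.

\smallskip

(d) Let $\gm\in T(F)$ be strongly regular. The conjugacy classes $\gm_a$ in the stable class of $\gm$ are indexed by their invariants $a\in A_T$. Every $f\in\Theta(G)$ is a locally constant function on the regular semisimple set, and we put
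\[
f^\chi(\gm):=\sum_{a\in A_T}\chi(a)^{-1}f(\gm_a)\qquad(\chi\in A_T^\vee).
\]
\end{Emp}

\begin{Emp}\label{E:stable}
{\bf $\E$-stable virtual characters.} Let $\E=(s,\C{H})$.

\smallskip

(a) Suppose that an admissible embedding satisfies $\C{T}\subseteq\C{H}$. Then $s\in\wh{T}^\Gm$ and
\begin{equation}\label{Eq:ZE}
Z_\E\subseteq(\wh{T}^\Gm)^0\cdot Z(\wh{G})^\Gm.
\end{equation}
Let $\Sigma_\E(T)\subseteq A_T^\vee$ be the set of classes of $s$ obtained from all such embeddings. By \eqref{Eq:ZE} it depends only on the equivalence class of $\E$. It is compatible with stable conjugation of $T$.

\smallskip

(b) We call $f\in\Theta(G)$ {\em $\E$-stable} if $f^\chi(\gm)=0$ for all $T$, all strongly regular $\gm\in T(F)$ and all $\chi\notin\Sigma_\E(T)$. If this holds for elliptic $T$, we say that $f$ is $\E$-stable on the elliptic set.

\smallskip

(c) By Theorem~\ref{T:int} and the Weyl integration formula, an $\E$-stable $f$ kills every test function whose integrals $\sum_a\chi(a)O_{\gm_a}$ vanish for all $\gm$ and all $\chi\in\Sigma_\E(T)$. The converse is seen on test functions with strongly regular support. So (b) agrees with the definition for generalized functions in \cite[1.7, 1.8]{KV}.
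\end{Emp}

\begin{Emp}\label{E:levi}
{\bf Levi subgroups.} Let $M\subseteq G$ be a Levi subgroup.

\smallskip

(a) We have $Z(\wh{M})^\Gm=(Z(\wh{M})^\Gm)^0\cdot Z(\wh{G})^\Gm$. For $T\subseteq M$, the groups $A_T$ and $\C{T}$ are the same for $M$ and for $G$. If $\E$ is a datum for $G$, we call $f\in\Theta(M)$ {\em $\E$-stable} if the condition of Section~\ref{E:stable}(b) holds for all $T\subseteq M$ and all $\gm$ strongly regular in $G$.

\smallskip

(b) A datum $\E'=(s,\C{H}')$ for $M$ and an element $z\in Z(\wh{M})^\Gm$ give the datum $\E'_z:=(sz,Z_{\wh{G}}(sz)^0\cdot\C{H}')$ for $G$.
\end{Emp}

\begin{Lem}\label{L:data}
(a) An $\E'$-stable element of $\Theta(M)$ is $\E'_z$-stable for every $z$.

\smallskip

(b) For generic $z\in(Z(\wh{M})^\Gm)^0$ we have $\E'_z=(sz,\C{H}')$ and $Z_{\E'_z}=Z_{\E'}$.

\smallskip

(c) Given $\chi\in A_T^\vee$, there is at most one equivalence class of data $\E$ with $\chi\in\Sigma_\E(T)$ and $\dim Z_\E=\dim\wh{T}^\Gm$.

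\smallskip

(d) If $T$ is elliptic and $\Sigma_\E(T)\neq\emptyset$, then $\E$ is elliptic.
\end{Lem}

\begin{proof}
(a) If $\C{T}\subseteq\C{H}'$, then $\C{T}\subseteq Z_{\wh{G}}(sz)^0\cdot\C{H}'$, and $s$, $sz$ have the same class in $A_T^\vee$.

(b) The roots of $\wh{G}$ outside $\wh{M}$ are non-trivial on $(Z(\wh{M})^\Gm)^0$. So $Z_{\wh{G}}(sz)^0=Z_{\wh{M}}(s)^0$ for generic $z$. Also $Z_{\wh{G}}(\C{H}')\subseteq\wh{M}$, since $\C{H}'$ contains a maximal torus of $\wh{M}$.

(c) Let $\E_1,\E_2$ be two such data. After conjugation, $\C{T}\subseteq\C{H}_1\cap\C{H}_2$ and $s_1,s_2$ have class $\chi$. For both data \eqref{Eq:ZE} is an equality, so $s_2\in s_1Z_{\E_1}$. Hence $\wh{H}_1\subseteq\wh{H}_2$, and by symmetry $\wh{H}_1=\wh{H}_2$. Finally, $\C{H}_i=\wh{H}_i\C{T}$.

(d) This follows from \eqref{Eq:ZE}.
\end{proof}

The next statement is proven in Section~\ref{S:ell}. In characteristic zero, part~(a) is due to Arthur \cite{Ar1} and part~(c) to Kazhdan \cite{Kaz}.

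\begin{Prop}\label{P:ell}
(a) Every $f\in\Theta(G)$ is uniquely a sum $\sum_Mi_M(f_M)$, where $M$ runs over representatives of the conjugacy classes of Levi subgroups and $f_M\in\Theta_\el(M)^{W(M)}$. In particular, $\Theta(G)=\Theta_\el(G)\oplus\Theta_\ind(G)$.

\smallskip

(b) Let $\E$ be a datum for $G$. The maps $i_M$ preserve $\E$-stability. Conversely, if $f$ is $\E$-stable, then so is every $f_M$.

\smallskip

(c) An element of $\Theta(G)$ vanishes at all elliptic strongly regular elements if and only if it lies in $\Theta_\ind(G)$.
\end{Prop}

\section{Proof of the Main Theorem}\label{S:main}

\begin{Emp}\label{E:hecke}
{\bf Hecke operators on characters.}
(a) Put $\wh{G}^\flat:=\wh{G}/Z(\wh{G})^\Gm$, and let $R$ be the algebra of regular class functions on $\wh{G}^\flat$. Its elements can be restricted to $\ov{S}_\varphi$ and to $D_T$.

\smallskip

(b) Let $i_1:[*/\un{G(F)}]\hookrightarrow\Bun_G$ be the open substack of trivial bundles. For $V\in\Rep\wh{G}^\flat$, the functor $i_1^*T_Vi_{1!}$ preserves complexes of finite length (see Section~\ref{E:FS}), so it acts on $\Theta(G)$. We denote this operator by $\sT_{\Tr V}$, and define $\sT_h$ for all $h\in R$ by linearity.

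\smallskip

(c) The parameter $\varphi_\pi$ is compatible with parabolic induction \cite[Theorem~IX.0.5]{FS}, so it depends only on the cuspidal support of $\pi$. The subspaces $\Theta_\el(G)$ and $\Theta_\ind(G)$ are graded by cuspidal support. Hence Proposition~\ref{P:ell}(a) identifies $\Theta^\el_\varphi(G)$ with
\[
\ov{\Theta}_\varphi:=\Theta_\varphi/(\Theta_\varphi\cap\Theta_\ind(G)).
\]
\end{Emp}

The module structure used in Section~\ref{E:can}(a) is given by the following result.

\begin{Prop}\label{P:act}
There is a natural linear map $h\mapsto\sT_h$ from $\C{O}_\varphi$ to $\End\Theta_\varphi$, which on restrictions of elements of $R$ gives the operators above. The $\sT_h$ preserve $\Theta_\varphi\cap\Theta_\ind(G)$ and make $\ov{\Theta}_\varphi$ an $\C{O}_\varphi$-module.
\end{Prop}

The next proposition is the main geometric input. For elliptic $T$ and $\on{char}F=0$ it follows from \cite{HKW}; compare \cite[Proposition~2.6]{KV}.

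\begin{Prop}\label{P:lef}
Let $T\subseteq G$ be any maximal torus, let $\chi\in A_T^\vee$, and let $h\in R$ be constant on $D_{T,\chi}$, with value $c$. Then
\[
(\sT_hf)^\chi(\gm)=c\cdot f^\chi(\gm)
\]
for every $f\in\Theta(G)$ and every strongly regular $\gm\in T(F)$.
\end{Prop}

The last proposition replaces the $z$-embeddings of \cite{Kal} used in \cite{KV}, which need not exist in positive characteristic.

\begin{Prop}\label{P:emb}
(a) Let $\eta:G\hookrightarrow G_1$ be an embedding of connected reductive groups which is an isomorphism on derived groups; for example, an automorphism of $G$. Let $\varphi_1$ be a semisimple parameter for $G_1$, and $\varphi=\wh{\eta}\circ\varphi_1$. Then the restriction $\eta^*$ maps $\Theta_{\varphi_1}$ to $\Theta_\varphi$, and $\sT_h\circ\eta^*=\eta^*\circ\sT_{h\circ\wh{\eta}}$ for all $h\in\C{O}_\varphi$.

\smallskip

(b) Given $\varphi$, there is such an $\eta$ for which $Z(G_1)$ is a torus and every irreducible representation of $G(F)$ with parameter $\varphi$ extends to $G_1(F)$.
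\end{Prop}

\begin{Emp}
\begin{proof}[Proof of Theorem~\ref{T:main}] There are four steps.

\smallskip

{\bf Step 1.} We show that
\begin{equation}\label{Eq:eigen}
\Theta^\el_\varphi(G)=\bigoplus_\ka\Theta^\el_{\varphi,\ka}(G),
\end{equation}
where $\ka$ runs over the semisimple conjugacy classes of $\ov{S}_\varphi$, and that $h\in R$ acts on the summand $\Theta^\el_{\varphi,\ka}(G)$ by the scalar $h(\ka)$.

Let $Y_{T,\chi}\subseteq\on{Spec}R$ be the image of $D_{T,\chi}$. It is closed, because a maximal torus of $\wh{G}^\flat$ is finite over $\on{Spec}R$. Only finitely many subsets $Y_{T,\chi}$ occur as $T$ and $\chi$ vary. Indeed, after conjugation $\wh{T}$ is a fixed $\Gm$-stable maximal torus, and $\wh{T}^\Gm$ is the fixed locus of a subgroup of the finite group of its automorphisms generated by the Weyl group and $\Gm$.

If $T$ is elliptic, then $Y_{T,\chi}$ is one point, the class of an element of finite order. Let $Y$ be the finite set of these points, and $I_Y\subseteq R$ its ideal. By Proposition~\ref{P:ell}(c), the linear forms $f\mapsto f^\chi(\gm)$ with $\gm$ elliptic separate the elements of $\ov{\Theta}_\varphi$. By Proposition~\ref{P:lef}, they are eigenvectors for $R$ with eigenvalues in $Y$. So $R$ acts on $\ov{\Theta}_\varphi$ through the semisimple algebra $R/I_Y$.

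The maximal ideals of the finitely generated algebra $\C{O}_\varphi/I_Y\C{O}_\varphi$ correspond to conjugacy classes of elements of bounded order in $\ov{S}_\varphi$. These are finite in number, so the algebra is Artinian. Both assertions follow.

\smallskip

{\bf Step 2.} Suppose that $Z(G)$ is a torus. We show that every $x\in\Theta^\el_{\varphi,\ka}(G)$ is $\E_{\varphi,\ka}$-stable.

The derived group of $\wh{G}$ is simply connected. So $Z_{\wh{G}}(\ka)$ is connected, and $\E_{\varphi,\ka}=(\ka,Z_{{}^LG}(\ka))$. If $Y_{T,\chi}$ contains the class of $\ka$, then for some admissible embedding $\ka$ lies in $\wh{T}^\Gm$ and has class $\chi$. Then $\C{T}$ centralizes $\ka$, hence $\chi\in\Sigma_{\E_{\varphi,\ka}}(T)$.

Choose $h\in R$ with $h(\ka)=1$ which vanishes on each of the finitely many closed sets $Y_{T,\chi}$ not containing the class of $\ka$. By Proposition~\ref{P:lef}, $\sT_hx$ is $\E_{\varphi,\ka}$-stable. By Step~1, $\sT_hx-x\in\Theta_\ind(G)$. Thus $x=(\sT_hx)_G$, which is $\E_{\varphi,\ka}$-stable by Proposition~\ref{P:ell}(b).

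\smallskip

{\bf Step 3.} We prove the same for arbitrary $G$. Take $\eta$ as in Proposition~\ref{P:emb}(b). Restriction maps $\Theta_\ind(G_1)$ into $\Theta_\ind(G)$, so it gives an $\C{O}_\varphi$-linear surjection $\bigoplus_{\varphi_1}\ov{\Theta}_{\varphi_1}\to\ov{\Theta}_\varphi$, where $\varphi_1$ runs over the lifts of $\varphi$. By Step~1, $x$ is congruent modulo $\Theta_\ind(G)$ to a sum of elements $\eta^*x_1$, where $x_1\in\Theta^\el_{\varphi_1,\ka_1}(G_1)$ and $\wh{\eta}(\ka_1)$ is conjugate to $\ka$ in $\ov{S}_\varphi$.

Let $T\subseteq G$ be a maximal torus and $T_1:=T\cdot Z(G_1)$. By Step~2, the function $a\mapsto x_1(\gm_a)$ on $A_T$ is a linear combination of pullbacks of elements of $\Sigma_{\E_{\varphi_1,\ka_1}}(T_1)$. These pullbacks lie in $\Sigma_{\E_{\varphi,\ka}}(T)$, because $\wh{\eta}$ maps $\C{T}_1$ onto $\C{T}$ and $\E_{\varphi_1,\ka_1}$ onto $\E_{\varphi,\wh{\eta}(\ka_1)}$. So each $\eta^*x_1$ is $\E_{\varphi,\ka}$-stable, and Proposition~\ref{P:ell}(b) gives the same for $x$.

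If $x\neq0$, then $\E_{\varphi,\ka}$ is elliptic, by Proposition~\ref{P:ell}(c) and Lemma~\ref{L:data}(d).

\smallskip

{\bf Step 4.} Apply Steps~1--3 to each Levi subgroup $M$. We get $\Theta_\el(M)=\bigoplus\Theta^\el_{\psi,\ka_M}(M)$. By Lemma~\ref{L:data}(b), each triple $(M,\psi,\ka_M)$ lies over exactly one pair $(\varphi,[\ka])$, up to conjugacy.

For $w\in W(M)$, the automorphism of ${}^LM$ dual to $w$ is induced by an element of $\wh{G}$, namely the Tits lift of the corresponding $\Gm$-fixed element of the Weyl group. So, by Proposition~\ref{P:emb}(a), the group $W(M)$ permutes the summands lying over a given pair $(\varphi,[\ka])$. Proposition~\ref{P:ell}(a) now gives $\Theta(G)=\bigoplus_{(\varphi,[\ka])}\Theta_{\varphi,[\ka]}$. Compatibility with parabolic induction gives $\Theta_{\varphi,[\ka]}\subseteq\Theta_\varphi$. This proves the first assertion.

Let $0\neq x\in\Theta^\el_{\psi,\ka_M}(M)$, and let $\E':=\E_{\psi,\ka_M}$, an elliptic datum for $M$. For generic $z$ the datum $\E'_z$ is equivalent to $\E_{\varphi,\ka}$, and $\dim Z_{\E'_z}=d(M)$. By Step~3, Lemma~\ref{L:data}(a) and Proposition~\ref{P:ell}(b), $i_M(x)$ is $\E'_z$-stable. This proves the second assertion.
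\end{proof}
\end{Emp}

\begin{Emp}
\begin{proof}[Proof of Corollary~\ref{C:main}]
(a) By the theorem, we only need the linear independence of the $\Theta_\E(G)$. The $\Theta^d(G)$ are independent, so we may fix $d=\dim Z_\E$.

Let $f\in\Theta^d(G)$, let $d(M)=d$, and let $\gm$ be strongly regular in $G$ and elliptic in $M$. By formula \eqref{Eq:vD} below, $f(\gm)$ is a non-zero multiple of $f_M(\gm)$. So, by Proposition~\ref{P:ell}(c), $f$ is determined by its values on the tori with $\dim\wh{T}^\Gm=d$. For these tori the sets $\Sigma_\E(T)$ are pairwise disjoint, by Lemma~\ref{L:data}(c).

\smallskip

(b), (c) By Proposition~\ref{P:ell}(b), it is enough to prove the following. Let $x\in\Theta_\el(M)$ satisfy the condition of $\E$-stability for the tori elliptic in $M$, and let $x_{\psi,\ka_M}$ be a non-zero component of $x$. Then $x_{\psi,\ka_M}$ is $\E$-stable, and a conjugate of $\psi$ has values in $\C{H}$.

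Write $\E':=\E_{\psi,\ka_M}=(\ka_M,\C{H}')$, and let $x'\neq0$ be the sum of the components of $x$ whose datum is equivalent to $\E'$. There are a torus $T$ elliptic in $M$, an element $\gm\in T(F)$ strongly regular in $G$, and $\chi\in\Sigma_{\E'}(T)$ with $x'^\chi(\gm)\neq0$. By Lemma~\ref{L:data}(c) for $M$, we have $x^\chi(\gm)=x'^\chi(\gm)$. Hence $\chi\in\Sigma_\E(T)$.

After conjugating $\E$, we thus have $\C{T}\subseteq\C{H}\cap\C{H}'$ and $s=\ka_Mz$ with $z\in(\wh{T}^\Gm)^0Z(\wh{G})^\Gm=Z(\wh{M})^\Gm$. This means that $\E=\E'_z$. So $\psi(W_F)\subseteq\C{H}'\subseteq\C{H}$, and Lemma~\ref{L:data}(a) finishes the proof.
\end{proof}
\end{Emp}

\section{Spectral action, and proof of Proposition~\ref{P:act}}\label{S:act}

\begin{Emp}\label{E:FS}
{\bf Results of Fargues--Scholze.} The following facts hold for every $F$.

\smallskip

(a) The category $D:=D_{\on{lis}}(\Bun_G,\qlbar)$ has a semi-orthogonal decomposition into the derived categories of smooth representations of the groups $G_b(F)$, $b\in B(G)$. We write $i_b^*$ for the restriction to a stratum, $i_{b\natural}$ for its left adjoint, and $i_{b!}$ for the extension by zero. The objects $i_{b\natural}\on{c-Ind}_J^{G_b(F)}\qlbar$, with $J$ open and pro-$p$, are compact generators \cite[Section~VII.7]{FS}.

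\smallskip

(b) Let $D^{\on{fl}}\subseteq D$ consist of the objects $A$ for which $\bigoplus_{b,n}H^n(i_b^*A)$ has finite length. These are the objects which are both compact and ULA. The category $D^{\on{fl}}$ is idempotent complete and has finite-dimensional $\Hom$ spaces. The Hecke operator $T_V$ preserves compact objects and ULA objects, and is adjoint on both sides to $T_{V^\vee}$ \cite[Theorem~IX.2.2]{FS}.

\smallskip

(c) The complexified Grothendieck group of $D^{\on{fl}}$ is $\sK=\bigoplus_b\Theta(G_b)$, with basis the classes of the $i_{b!}\rho$ for irreducible $\rho$. Let $\pr_1:\sK\to\Theta(G)$ be the projection. Each $i_{b!}\rho$ has an $L$-parameter, namely the composition of $\varphi_\rho$ with a twisted embedding ${}^LG_b\to{}^LG$ \cite[Theorem~IX.7.2]{FS}. So $\sK=\bigoplus_\varphi\sK_\varphi$.

\smallskip

(d) Let $\Par_G$ be the stack of $L$-parameters, and $\C{V}$ the vector bundle on it attached to $V\in\Rep\wh{G}$. Under the spectral action \cite[Section~X.1]{FS}, $\C{V}$ acts as $T_V$. So the algebra $\End\C{V}$ acts on the functor $T_V$, compatibly with sums and tensor products.

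\smallskip

(e) Let $Q$ be a finite quotient of $W_F$ through which it acts on $\wh{G}$. For $U\in\Rep(\wh{G}\rtimes Q)^I$, the tautological action of $W_F^I$ on $\C{U}$ induces the geometric one on $T_U$. Given $\wh{G}$-maps $\al:V\to U$, $\beta:U\to V$ and $w\in W_F^I$, we call $\beta\circ w\circ\al\in\End\C{V}$ an {\em excursion endomorphism}. For $V$ trivial these are the excursion operators of V.~Lafforgue, as used in \cite{FS}.
\end{Emp}

\begin{Lem}\label{L:exc}
Every element of $\End_{S_\varphi}(V)$ is the value $e(\varphi)$ of an excursion endomorphism $e\in\End\C{V}$.
\end{Lem}

\begin{proof}
The image of $\varphi$ in $\wh{G}\rtimes Q$ is generated by finitely many elements $\varphi(w_1),\dots,\varphi(w_n)$ and has reductive Zariski closure. So the $\wh{G}$-orbit of this tuple is closed \cite{Ri}, and its stabilizer is $S_\varphi$. Since $\wh{G}$ is linearly reductive, every element of $\End_{S_\varphi}(V)$ is the value at this tuple of an equivariant regular map $(\wh{G}\rtimes Q)^n\to\End V$.

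By the Peter--Weyl theorem, such a map has the form $g\mapsto\Tr_{U'}((1\otimes g)\circ v)$, with $U'\in\Rep(\wh{G}\rtimes Q)^n$ and $v\in\End_{\wh{G}}(V\otimes U')$. Choose $U_0\in\Rep(\wh{G}\rtimes Q)$ containing $V\otimes U'^\vee$ as a $\wh{G}$-summand. Take $U=U_0\boxtimes U'$ and $w=(1,w_1,\dots,w_n)$, with $\al$ given by $v$ and $\beta$ by contraction.
\end{proof}

\begin{Emp}\label{E:constr}
{\bf Main construction.} Let $V\in\Rep\wh{G}^\flat$ and $e\in\End\C{V}$.

\smallskip

(a) For $A\in D^{\on{fl}}$, decompose $T_VA=\bigoplus_{c\in\B{C}}(T_VA)_c$ according to the generalized eigenvalues of $e$, and put
\[
[V,e](A):=\sum_cc\cdot[(T_VA)_c]\in\sK.
\]
This is additive in exact triangles, so it defines an operator on $\sK$. Since $e\otimes1$ and $1\otimes e'$ commute, we have $[V,e]\circ[V',e']=[V\otimes V',e\otimes e']$. Also $[V,e]+[V',e']=[V\oplus V',e\oplus e']$.

\smallskip

(b) Let $A=i_{b'!}\rho'$ have parameter $\varphi$. The composition factors of $H^n(i_b^*T_VA)$ under $G_b(F)\times\End\C{V}$ have the form $\rho\boxtimes N$, with $N$ a simple finite-dimensional module. Such a factor contributes $(-1)^n\Tr(e|N)\cdot[i_{b!}\rho]$ to $[V,e](A)$.

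A function $z$ on $\Par_G$ acts on $A$ by $z(\varphi)$. Since $z\otimes1=1\otimes z$ in $\End\C{V}$, it acts on $T_VA$, and on $N$, by the same scalar. In particular, $[V,e]$ preserves $\sK_\varphi$. If $e(\varphi)=0$, then $e$ is nilpotent on $N$, by the Cayley--Hamilton theorem. So the two-sided ideal of such $e$ kills $N$, and by Lemma~\ref{L:exc} $N$ is a module over $\End_{S_\varphi}(V)$.

\smallskip

(c) By (b), the operator $[V,e]$ on $\sK_\varphi$ depends only on the class of $e(\varphi)$ modulo commutators in $\End_{S_\varphi}(V)$, and it does so linearly. This class is determined by the function
\[
h_{V,e}:\ka\mapsto\Tr(\ka\circ e(\varphi)|V),
\]
which lies in $\C{O}_\varphi$. Two representations $V,V'$ can be compared inside $V\oplus V'$. Hence the operator depends only on $h_{V,e}$.

\smallskip

(d) Every irreducible representation of $\ov{S}_\varphi$ occurs in some $V$. So by Lemma~\ref{L:exc} every element of $\C{O}_\varphi$ has the form $h_{V,e}$. Thus $h_{V,e}\mapsto[V,e]$ is a well-defined action of the algebra $\C{O}_\varphi$ on $\sK_\varphi$. We define
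\[
\sT_{h_{V,e}}:=\pr_1\circ[V,e]|_{\Theta_\varphi}.
\]
For $e=1$ this is the operator of Section~\ref{E:hecke}(b).
\end{Emp}

Let $\Psi(M)$ be the complex torus of unramified characters of $M(F)$.

\begin{Lem}\label{L:reg}
Let $M\subseteq G_b$ be a Levi subgroup, $\sigma$ an irreducible representation of $M(F)$, and $\tau$ a test function on $G(F)$. Put
\[
y_\xi:=\pr_1[V,e](i_{b!}i_M(\sigma\otimes\xi))\qquad(\xi\in\Psi(M)).
\]
Then $\xi\mapsto\langle y_\xi,\tau\rangle$ is a regular function on $\Psi(M)$.
\end{Lem}

\begin{proof}
Let $\C{B}:=\B{C}[\Psi(M)]$, and let $\rho_{\C{B}}:=i_M(\sigma\otimes\C{B})$ be the universal family. Choose an open pro-$p$ subgroup $J\subseteq G(F)$ under which $\tau$ is bi-invariant. Then
\[
(i_1^*T_Vi_{b!}\rho_{\C{B}})^J=R\Hom(P,i_{b!}\rho_{\C{B}}),\qquad P:=T_{V^\vee}i_{1!}\on{c-Ind}_J^{G(F)}\qlbar,
\]
and $P$ is compact. For a generator from Section~\ref{E:FS}(a) in place of $P$, the right-hand side is zero or a finitely generated projective $\C{B}$-module $\rho_{\C{B}}^{J'}$. So our complex is perfect over $\C{B}$. Its formation commutes with specialization, since all the functors are linear and preserve colimits. The function in question is the trace of its $\C{B}$-linear endomorphism $e\circ\tau$.
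\end{proof}

\begin{Lem}\label{L:cusp}
Let $f\in\Theta(G)$ lie outside $\Theta_\ind(G)$. Then there is a test function $\tau$ with $\langle f,\tau\rangle\neq0$ which is killed by $\Theta_\ind(G)$, and by all irreducible characters whose cuspidal support lies outside one $\Psi(G)$-orbit.
\end{Lem}

\begin{proof}
Choose a linear form $\la$ on $\Theta(G)/\Theta_\ind(G)$, concentrated on one cuspidal support, with $\la(f)=1$. For $u\in\B{C}[\Psi(G)]$ put
\[
\la_u(x):=\sum_{\xi\in\Psi(G)}u(\xi)\la(x\otimes\xi^{-1}).
\]
The sum is finite, because cuspidal supports have finite stabilizers in $\Psi(G)$. The form $\la_u$ lives on one Bernstein component and kills $\Theta_\ind(G)$, and $\la_u(x\otimes\xi)$ is regular in $\xi$. By the trace Paley--Wiener theorem \cite{BDK}, it is given by a test function. Finally, we can choose $u$ so that $\la_u(f)=1$.
\end{proof}

\begin{Emp}
\begin{proof}[Proof of Proposition~\ref{P:act}]
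Put $\mathsf{N}:=\Theta_\ind(G)\oplus\bigoplus_{b\neq1}\Theta(G_b)$, so that $\ov{\Theta}_\varphi=\sK_\varphi/(\sK_\varphi\cap\mathsf{N})$. It suffices to show that $\pr_1[V,e](\mathsf{N})\subseteq\Theta_\ind(G)$.

The weights of $V$ have trivial image in $\pi_1(G)_\Gm=\pi_0(\Bun_G)$, so $T_V$ preserves each component of $\Bun_G$. Each component has one basic point. Hence basic $b\neq1$ contribute zero. The remaining generators of $\mathsf{N}$ are the $i_{b!}i_M(\sigma)$ with $d(M)>d(G)$.

In the notation of Lemma~\ref{L:reg}, suppose that $y_1\notin\Theta_\ind(G)$, and apply Lemma~\ref{L:cusp} to $y_1$. Then $\langle y_\xi,\tau\rangle\neq0$ for $\xi$ in a dense open subset of $\Psi(M)$.

The torus $(Z(\wh{M})^\Gm)^0$ maps onto $\Psi(M)$. If $z\mapsto\xi$, then $y_\xi$ has parameter $\varphi_1z^{\deg}$ for a fixed $\varphi_1$ with values in ${}^LM$. This follows from Section~\ref{E:FS}(c) and the compatibility of parameters with induction and twisting. By the choice of $\tau$, there is a parameter $\varphi_2$ such that, for generic $z$, $\varphi_1z^{\deg}$ is conjugate to $\varphi_2z'^{\deg}$ for some $z'\in(Z(\wh{G})^\Gm)^0$.

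Now take the characteristic polynomial of a Frobenius element in a faithful representation of $\wh{G}\rtimes Q$. As a function of $z$ it has finite fibers, so its generic values form a set of dimension $d(M)$. As a function of $z'$ its values form a set of dimension at most $d(G)$. This is a contradiction.
\end{proof}
\end{Emp}

\section{Proof of Proposition~\ref{P:lef}}\label{S:lef}

Replacing $h$ by $h-c$, we assume that $c=0$.

\begin{Emp}
{\bf Reduction to integral representations.}
(a) The space $\Theta(G)$ is spanned by the $i_M(\sigma\otimes\xi)$, where $\xi\in\Psi(M)$ and $\sigma$ has an admissible lattice. This follows from Dat's Langlands classification for the $\ell$-adic absolute value \cite{Da}, since a representation which is tempered in that sense has bounded matrix coefficients; see \cite[Appendix~C]{HKW}. The characteristic of $F$ plays no role here.

\smallskip

(b) The vanishing of $(\sT_hf)^\chi$ on the strongly regular part of $T(F)$ means that $\sT_hf$ kills a set of test functions depending only on $T$ and $\chi$. By Lemma~\ref{L:reg}, for $f=i_M(\sigma\otimes\xi)$ this is a Zariski closed condition on $\xi$. So we may take $\xi$ of finite order.

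\smallskip

(c) Thus we may assume that $f$ is the character of $L\otimes_{\C{O}}\qlbar$. Here $\C{O}$ is the ring of integers of a large finite extension of $\B{Q}_\ell$, and $L$ is a smooth $\C{O}[G(F)]$-module whose invariants under open pro-$p$ subgroups are finite free. After scaling, $h$ is an $\C{O}$-linear combination of characters of $\wh{G}^\flat$, and $\chi$ has values in $\C{O}$.

\smallskip

(d) Fix $n$, and put $\La:=\C{O}/\ell^n$ and $A:=i_{1!}(L/\ell^n)$, a ULA sheaf on $\Bun_G$. Let $C$ be a completed algebraic closure of $F$. From now on all stacks are taken over $S:=\on{Spd}C$, and modifications are made at the point $\infty$ of the Fargues--Fontaine curve given by $C$.
\end{Emp}

\begin{Emp}\label{E:cc}
{\bf Characteristic classes.} We use \cite[Section~4]{HKW} and \cite{GHW}. These are general results on v-stacks, in which $F$ does not appear. For a stack $X$, let $K_X$ be its dualizing complex, $\Delta_X$ its diagonal and $\In X$ its inertia stack. For a ULA complex $B$ on $X$, the composition of coevaluation and evaluation
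\begin{equation}\label{Eq:cc}
\Delta_{X!}\La\to\B{D}B\boxtimes B\to\Delta_{X*}K_X
\end{equation}
is, by base change, a class $\cc(B)\in H^0(\In X,K_{\In X})$. It has the following properties.

\smallskip

(a) It commutes with restriction to open substacks, and with pushforward along proper representable maps.

\smallskip

(b) Let a unimodular locally pro-$p$ group $H$ act on a locally profinite set $Y$. Then
\[
H^0([\un{Y}/\un{H}],K)=\Hom_H(C_c^\infty(Y,\La)\otimes\on{Haar}(H),\La).
\]
For $X=[S/\un{H}]$ we have $\In X=[\un{H}/\un{H}]$, and $\cc(B)$ is the character of the admissible complex $B$.
\end{Emp}

We also need a pullback formula. Characteristic classes of smooth pullbacks, and the strongly regular locus of $\In\Bun_G$, were studied by Gulotta \cite{Gu}. The case we need has a short direct proof.

\begin{Lem}\label{L:pull}
Let $H$ be a connected reductive group over $C$, let $u:X\to Y$ be the flag bundle of an $H$-torsor on $Y$, and let $B$ be ULA on $Y$. Let $Y'\subseteq\In Y$ be an open substack over which the tautological automorphism of the torsor is regular semisimple. Then over $Y'$ the map $\In(u)$ is finite \'etale, and $\cc(u^*B)=\In(u)^*\cc(B)$.
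\end{Lem}

\begin{proof}
Factor $\Delta_X$ as $X\xrightarrow{\delta}X\times_YX\xrightarrow{\Delta'}X\times X$, and put $\omega:=u^!\La=\La(d)[2d]$. Apply $(u\times1)^!(1\times u)^*$ to the maps \eqref{Eq:cc} for $B$. By smooth base change we get
\begin{equation}\label{Eq:pull}
\Delta'_!\omega\to\B{D}(u^*B)\boxtimes u^*B\to\Delta'_*\pr_1^*K_X.
\end{equation}
The coevaluation of $u^*B$ is the first arrow, preceded by $\Delta'_!$ of the Gysin map $[\delta]:\delta_!\La\to\omega$. Indeed, both correspond by adjunction to the identity of $u^*B$. The evaluation of $u^*B$ is the second arrow, followed by restriction along $\delta$.

Put $X^+:=X\times_Y\In Y$, with projection $\pr:X^+\to\In Y$. It is the fiber product of $\Delta_X$ and $\Delta'$. Its map to $X\times_YX$ is $g:(x,\al)\mapsto(x,\al x)$, and $g^{-1}(\delta(X))=\In X$. By base change,
\[
\Hom(\Delta'_!\omega,\Delta_{X*}K_X)=H^0(X^+,\pr^*K_{\In Y}),
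\]
and \eqref{Eq:pull}, followed by restriction along $\delta$, corresponds to $\pr^*\cc(B)$. Therefore
\[
\cc(u^*B)=g^*[\delta]\cup\pr^*\cc(B),\qquad g^*[\delta]\in H^0_{\In X}(X^+,\omega)=H^0(\In X,\In(u)^!\La).
\]

The graph of a regular semisimple element acting on the flag variety meets the diagonal transversally, since no root takes the value $1$ on it. So $\In(u)$ is finite \'etale over $Y'$, and there $g^*[\delta]$ is a locally constant function. Its values can be computed on the geometric fibers of $\pr$. They are the multiplicities of these transversal intersections, hence equal $1$.
\end{proof}

\begin{Emp}\label{E:inertia}
{\bf The strongly regular part of $\In\Bun_G$.}
(a) An automorphism of a $G$-bundle defines a map from the curve to the affine scheme $G/\!/G$. The global functions on the curve form the sheaf $\un{F}$, so we get a map $\In\Bun_G\to\un{(G/\!/G)(F)}$.

The map $T^{\on{sr}}\to G/\!/G$ is \'etale, and the pullback of $[G/G]$ along it is $T^{\on{sr}}\times[*/T]$. Choose a compact open neighborhood $U\subseteq T^{\on{sr}}(F)$ of $\gm$ which embeds into $(G/\!/G)(F)$. Then the open and closed substack of $\In\Bun_G$ lying over $U$ is $\un{U}\times\Bun_T$.

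\smallskip

(b) The stack $\Bun_T$ is a disjoint union of copies of $[S/\un{T(F)}]$, indexed by $B(T)$. Translation by a $T$-bundle of class $\la$ identifies the neutral component with the component $\la$, and its effect on $H^0(K)$ depends only on $\la$. So for a ULA complex $B$ on $\Bun_G$, the restriction of $\cc(B)$ to $\un{U}\times\Bun_T$ is a family $(\cc_\la(B))_{\la\in B(T)}$ of elements of
\[
\C{D}:=H^0(\un{U}\times[S/\un{T(F)}],K).
\]
By Section~\ref{E:cc}(b), $\C{D}$ is the module of $\La$-valued generalized functions on $U$.

\smallskip

(c) For $a\in A_T$, the component $a$ is the open substack of $[\un{G(F)}/\un{G(F)}]$ formed by the conjugacy classes $t_a$ with $t\in U$. So $\cc_a(B)$ is the restriction of the character of $i_1^*B$ to this substack. If this character is given there by a locally constant function $f'$, then the Weyl integration formula gives
\begin{equation}\label{Eq:weyl}
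\cc_a(B)(t)=|D_G(t)|\cdot f'(t_a).
\end{equation}
Here $D_G$ is the Weyl discriminant. The factor $|D_G(t)|$ is a unit of $\La$ independent of $a$.
\end{Emp}

\begin{Emp}\label{E:gal}
{\bf Bott--Samelson correspondences.}
(a) The torus $T$ splits over the completed local ring of the curve at $\infty$. Let $\Gr=LG/L^+G$ be the affine Grassmannian at $\infty$, let $I\subseteq L^+G$ be an Iwahori subgroup containing $L^+T$, and let $P_s\supseteq I$ be the minimal parahorics. Let $\mathbf{w}$ be a word consisting of simple affine reflections $s_1,\dots,s_r$ and an element $\varpi$ of length zero. As in \cite[Section~VI.5]{FS}, consider
\[
m:Z_{\mathbf{w}}:=L^+G\times^IP_{s_1}\times^I\cdots\times^IP_{s_r}/I\to\Gr,\qquad(g_0,\dots,g_r)\mapsto g_0\cdots g_r\varpi.
\]
The set $Z^T_{\mathbf{w}}$ of $L^+T$-fixed points is finite, and $m$ maps it to $X_*(T)\subseteq\Gr$.

\smallskip

(b) Let $\C{Z}_{\mathbf{w}}$ classify modifications $\C{F}_1\dashrightarrow\C{F}_2$ of $G$-bundles at $\infty$, together with $I$-reductions $\C{I}_0,\dots,\C{I}_r$ of their common $LG$-torsor. We require that $\C{I}_0$ refines $\C{F}_1$, that $\C{I}_r\varpi$ refines $\C{F}_2$, and that $\C{I}_{j-1},\C{I}_j$ induce the same $P_{s_j}$-reduction. Let $p_1,p_2:\C{Z}_{\mathbf{w}}\to\Bun_G$ be the projections.

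The fiber of $p_1$ is $Z_{\mathbf{w}}$, and $p_{1*}p_2^*$ is the Hecke operator with kernel $m_*\La$. By Beauville--Laszlo gluing, each $p_i$ is a composition of one flag bundle for $G_C$ and $r$ flag bundles for $\on{PGL}_2$.

\smallskip

(c) Consider either of these towers over $\un{U}\times\Bun_T$. Suppose inductively that the reductions chosen so far are $L^+T$-fixed. Then $t\in U$ acts on the next flag variety through a maximal torus, and the roots involved are roots of $G$. So $t$ is regular there, and its fixed points are the $T$-fixed points. Hence Lemma~\ref{L:pull} applies to every step.

A modification does not change the image of an automorphism in $G/\!/G$. It follows that the part of $\In\C{Z}_{\mathbf{w}}$ lying over $U$ is $\un{U}\times\Bun_T\times Z^T_{\mathbf{w}}$. The map $\In(p_1)$ is the projection. On the sheet of $z\in Z^T_{\mathbf{w}}$, the map $\In(p_2)$ modifies the $T$-bundle by $m(z)$, so it is the translation by a $T$-bundle of class $m(z)$.

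\smallskip

(d) Applying Lemma~\ref{L:pull} to the steps of $p_2$, and Section~\ref{E:cc}(a) to $p_1$, we obtain
\begin{equation}\label{Eq:BS}
\cc_\la(p_{1*}p_2^*A)=\sum_{z\in Z^T_{\mathbf{w}}}\cc_{\la+m(z)}(A)\qquad(\la\in B(T)).
\end{equation}
\end{Emp}

\begin{Emp}\label{E:sat}
{\bf Passage to Satake sheaves.}
(a) Let $\C{C}$ be the category of $L^+G$-equivariant $\B{Z}_\ell$-complexes on $\Gr$ with bounded support and perfect stalks. By \cite[Section~VI.6]{FS}, it is equivalent to its analog for the (Witt vector) affine Grassmannian over $\ov{\B{F}}_q$. Since stabilizers are connected, it is generated by the extensions by zero of the constant sheaves on the orbits, hence also by the Satake sheaves $\C{S}_V$. A class $[\C{K}]\in K_0(\C{C})$ is determined by the Euler characteristics $\epsilon_\nu(\C{K})$ of its stalks at the points $\nu\in X_*(T)$.

\smallskip

(b) Over $\ov{\B{F}}_q$, the Euler characteristic of a torus-equivariant complex can be computed on the fixed locus. Apply this to the fibers of $m$ and to the semi-infinite orbits. We get
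\[
\epsilon_\nu(m_*\B{Z}_\ell)=\#\{z\in Z^T_{\mathbf{w}}\mid m(z)=\nu\},\qquad
\epsilon_\nu(\C{S}_V)=(-1)^{\langle2\rho,\nu\rangle}\dim V[\nu].
\]
For $V\in\Rep\wh{G}^\flat$ the sign is $1$, since $(2\rho)(-1)\in Z(\wh{G})^\Gm$.

If $\mathbf{w}$ is a reduced word for the translation by a dominant $\mu$, then $m$ has image $\Gr_{\leq\mu}$ and $\epsilon_\mu(m_*\B{Z}_\ell)>0$. By triangularity, the classes $[m_*\B{Z}_\ell]$ span $K_0(\C{C})\otimes\B{Q}$.

\smallskip

(c) For $\C{K}\in\C{C}$, let $T_{\C{K}}$ be the Hecke operator with kernel $\C{K}$. By (a) it preserves ULA complexes. For an open pro-$p$ subgroup $J$, the complexes $(i_1^*T_{\C{K}}A)^J$ for varying $n$ are the reductions of one perfect $\C{O}$-complex. So the characters of the $i_1^*T_{\C{K}}A$ are the reductions of one $\C{O}$-valued generalized function, which is additive in $\C{K}$. For $\C{K}=\C{S}_V$ it is $\sT_{\Tr V}f$, because Hecke operators commute with change of coefficients.

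\smallskip

(d) Let $a\in A_T$. Both sides of the equality
\[
\cc_a(T_{\C{K}}A)=\sum_\nu\epsilon_\nu(\C{K})\cc_{a+\nu}(A)
\]
are additive in $\C{K}$, by (c) and Section~\ref{E:inertia}(c). By \eqref{Eq:BS} it holds for $\C{K}=m_*\B{Z}_\ell$. So by (b), for each $V\in\Rep\wh{G}^\flat$ there is an integer $N\neq0$, {\em independent of $n$}, such that
\begin{equation}\label{Eq:lef}
N\cdot\cc_a(T_VA)=N\cdot\sum_\nu\dim V[\nu]\cdot\cc_{a+\nu}(A).
\end{equation}
\end{Emp}

\begin{Emp}
\begin{proof}[End of the proof of Proposition~\ref{P:lef}]
Extend $\la\mapsto\cc_\la(A)$ to an $\C{O}$-linear map $\mathbf{c}:\C{O}[X^*(D_T)]\to\C{D}$. We view the source as a ring of functions on $D_T$. The element $1_\chi:=\sum_{a\in A_T}\chi(a)^{-1}a$ vanishes outside $D_{T,\chi}$. As $h$ vanishes on $D_{T,\chi}$, we have $1_\chi\cdot h|_{D_T}=0$.

Choose one $N$ for all the representations occurring in $h$. Summing \eqref{Eq:lef} over them and over $a$, and using \eqref{Eq:weyl}, we find the following equality in $\C{D}$:
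\[
N\cdot|D_G|\cdot(\sT_hf)^\chi=N\cdot\mathbf{c}(1_\chi\cdot h|_{D_T})=0.
\]
So $N\cdot(\sT_hf)^\chi(\gm)$ is divisible by $\ell^n$ for every $n$, and hence is zero.
\end{proof}
\end{Emp}

\section{Proof of Proposition~\ref{P:emb}}\label{S:emb}

\begin{Emp}\label{E:cliff}
{\bf Restriction of representations.} Let $\eta$ be as in the proposition. The subgroup $Z(G_1)(F)G(F)$ is closed and normal in $G_1(F)$, with compact abelian quotient. In every characteristic, the restriction to $G(F)$ of an irreducible representation $\pi_1$ is semisimple of finite length, and every irreducible representation of $G(F)$ occurs in such a restriction \cite{He}. The constituents of $\pi_1|_{G(F)}$ have parameter $\wh{\eta}\circ\varphi_{\pi_1}$ \cite[Theorem~IX.6.1]{FS}.

Decomposing $\End_{G(F)}(\pi_1)$ under $G_1(F)$, we see that $\pi_1|_{G(F)}$ is irreducible unless $\pi_1\otimes\omega\simeq\pi_1$ for some character $\omega\neq1$ of $G_1(F)/G(F)$.
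\end{Emp}

\begin{Emp}
{\bf Proof of part~(a).} Write $\eta$ also for the map $\Bun_G\to\Bun_{G_1}$. The Satake sheaf of $\wh{\eta}^*U$ is the direct image of that of $U$. By base change this gives isomorphisms
\[
T_U\circ\eta^*\simeq\eta^*\circ T_{\wh{\eta}^*U};
\]
see the proof of \cite[Theorem~IX.6.1]{FS} and \cite[Claim~5.3]{KV}. They are $W_F^I$-equivariant, functorial in $U$ and compatible with fusion. So they intertwine an excursion endomorphism $e$ with the excursion endomorphism $\wh{\eta}^*e$ given by the same data.

By Lemma~\ref{L:exc}, we can write $h=h_{V,e}$ with $e$ an excursion endomorphism. Then $h\circ\wh{\eta}=h_{\wh{\eta}^*V,\wh{\eta}^*e}$. The preimage under $\eta$ of the trivial stratum consists of basic points. So on the neutral component of $\Bun_G$ the sheaf $\eta^*i_{1!}\pi_1$ equals $i_{1!}(\pi_1|_{G(F)})$. Since $T_V$ preserves components, taking stalks at the trivial bundle gives the assertion.\qed
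\end{Emp}

\begin{Emp}
{\bf Proof of part~(b).} We adapt the construction of \cite{Kal}, letting it depend on $\varphi$.

\smallskip

(i) Embed $Z(G)$ into a torus $Z_0$, and put $G_0:=(G\times Z_0)/Z(G)$ and $C_0:=G_0/G$. Choose a finite separable extension $F'/F$ which splits $G_0$ and for which the image of $\varphi:W_{F'}\to\wh{G}$ has connected Zariski closure $\C{L}$. Put
\[
C_1:=\on{Res}_{F'/F}C_0,\qquad G_1:=G_0\times_{C_0}C_1,
\]
where $C_1\to C_0$ is the norm map. Then $G_1/G=C_1$. The center of $G_1$ is an extension of $Z_0$ by the kernel of the norm map, so it is a torus.

\smallskip

(ii) For $i=0,1$ the group $\wh{G}_i$ is a central extension of $\wh{G}$ by $\wh{C}_i$, so ${}^LG$ acts on it. For $s\in S_\varphi$ with lift $\tilde s\in\wh{G}_i$, the cocycle $w\mapsto\tilde s\cdot\varphi(w)(\tilde s)^{-1}$ defines a class $\delta_i(s)\in H^1(W_F,\wh{C}_i)$.

On $W_{F'}$, the cocycle for $i=0$ factors through a homomorphism from $\C{L}$ to the finite group $\wh{C}_0\cap[\wh{G}_0,\wh{G}_0]$. So it is trivial there. By Shapiro's lemma, $\delta_1(s)$ is the restriction of $\delta_0(s)$ to $W_{F'}$. Hence $\delta_1(s)=1$.

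\smallskip

(iii) Let $\pi$ have parameter $\varphi$, and choose an irreducible $\pi_1$ whose restriction contains $\pi$. Its parameter $\varphi_1$ can be taken to lift $\varphi$. Suppose that $\pi_1\otimes\omega\simeq\pi_1$. Extend $\omega$ to $C_1(F)$, and let $\mathbf{a}\in H^1(W_F,\wh{C}_1)$ be its parameter.

By compatibility with twisting, $\mathbf{a}\varphi_1=\tilde s\varphi_1\tilde s^{-1}$ for some $\tilde s\in\wh{G}_1$. The image $s$ of $\tilde s$ lies in $S_\varphi$, and $\mathbf{a}=\delta_1(s)=1$. So $\omega=1$, and $\pi_1|_{G(F)}=\pi$ by Section~\ref{E:cliff}.\qed
\end{Emp}

\section{Elliptic virtual characters, and proof of Proposition~\ref{P:ell}}\label{S:ell}

\begin{Emp}\label{E:exp}
{\bf Exponents.}
(a) We take all Levi subgroups to contain a fixed minimal one $M_0$. The spaces $\mathfrak{a}_M^*:=\Hom_F(M,\B{G}_m)\otimes\B{R}$ lie in $\mathfrak{a}^*_{M_0}$, on which we fix a Weyl-invariant scalar product. Each $\nu\in\mathfrak{a}_M^*$ defines a positive character $e^\nu$ of $M(F)$. An irreducible representation $\sigma$ of $M(F)$ has {\em exponent} $\nu$ if $\sigma\otimes e^{-\nu}$ has unitary central character. For $x\in\Theta(M)$, let $x_\nu$ be its part of exponent $\nu$.

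\smallskip

(b) Let $f$ be tempered and $P=MN$. The exponents of $r_Pf$ are non-negative combinations of the projections to $\mathfrak{a}_M^*$ of the roots in $N$. The {\em weak Jacquet module} $r^w_Pf:=(r_Pf)_0$ is tempered, and the operations $r_P^w$ are transitive. Also, $i_M$ preserves temperedness. See \cite[Sections~III.2, III.3]{Wa}, where $F$ is arbitrary.
\end{Emp}

\begin{Lem}\label{L:weak}
The virtual character $r_P^wf$ depends only on $M$. In particular, it is $W(M)$-invariant.
\end{Lem}

\begin{proof}
Let $\pi$ be irreducible and tempered, and let $P^-$ be opposite to $P$. As $\pi$ is unitary, Casselman's duality gives $\ov{r_P\pi}=r_P(\pi^\vee)=(r_{P^-}\pi)^\vee$. Take the parts of exponent zero. Their constituents are tempered, hence unitary, so $r^w_P\pi=r^w_{P^-}\pi$ in $\Theta(M)$.

Two adjacent parabolic subgroups with Levi factor $M$ lie in a common parabolic subgroup, and become opposite in its Levi factor. So the general case follows by transitivity.
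\end{proof}

The next lemma is a variant of the estimate behind the Langlands classification.

\begin{Lem}\label{L:extr}
Let $\nu\in\mathfrak{a}_M^*$, and choose $P=MN$ with $\langle\nu,\al\rangle\leq0$ for all roots $\al$ in $N$. Let $x\in\Theta^t_\el(L)\otimes e^\mu$. Assume that $|\mu|<|\nu|$, or that $|\mu|=|\nu|$ and $\dim L\geq\dim M$. Then
\[
(r_Pi_Lx)_\nu=\sum_ww(x),
\]
where $w$ runs over the elements of the Weyl group with $wL=M$ and $w\mu=\nu$, modulo the Weyl group of $M$.
\end{Lem}

\begin{proof}
By the geometric lemma, $r_Pi_Lx$ is the sum over double cosets $w$ of the terms $i^M_{M\cap wL}r^{wL}_{P\cap wL}w(x)$. An exponent of such a term is the projection to $\mathfrak{a}_M^*$ of $w\mu+\beta$, where $\beta$ is a non-negative combination of projected roots in $N\cap wL$. If it equals $\nu$, then
\[
|\nu|^2=\langle\nu,w\mu\rangle+\langle\nu,\beta\rangle\leq\langle\nu,w\mu\rangle.
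\]
Since $|\mu|\leq|\nu|$, this forces $w\mu=\nu$. Then $\beta$ projects to zero in $\mathfrak{a}_M^*$, so $\beta=0$.

Thus only the weak Jacquet module of $w(x\otimes e^{-\mu})$ contributes, and it vanishes unless $wL\subseteq M$. As $\dim L\geq\dim M$, we get $wL=M$.
\end{proof}

\begin{Lem}\label{L:par}
The maps $i_M$ and $f\mapsto(r_Pf)_\nu$ preserve $\E$-stability.
\end{Lem}

\begin{proof}
We use the character formulas of van Dijk \cite{vD} and Casselman \cite{Ca}. Both hold in every characteristic; see \cite{HL}. The first one reads
\begin{equation}\label{Eq:vD}
|D_G(\gm)|^{1/2}(i_Mx)(\gm)=\sum_{\gm'}|D_M(\gm')|^{1/2}x(\gm'),
\end{equation}
where $\gm'$ runs over the $M(F)$-conjugacy classes contained in the $G(F)$-class of $\gm$. Sum it over the stable class of $\gm$ against $\chi^{-1}$, and group the $\gm'$ into stable classes in $M$. We find that $(i_Mx)^\chi(\gm)$ is a linear combination of terms $x^{\chi'}(\gm')$, with $(\gm',\chi')$ stably conjugate in $G$ to $(\gm,\chi)$. This proves the first claim.

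Let $T\subseteq M$, and let $A_M$ be the split center of $M$. Casselman's formula gives
\[
f(z\gm_a)=\delta_P^{1/2}(z\gm)\cdot(r_Pf)(z\gm_a)\qquad(a\in A_T)
\]
for all $z\in A_M(F)$ that contract $N$ strongly enough. If $f$ is $\E$-stable and $\chi\notin\Sigma_\E(T)$, it follows that $(r_Pf)^\chi(z\gm)=0$ for these $z$.

Write $r_Pf=\sum_\omega x^{(\omega)}$ according to the characters $\omega$ of $A_M(F)$. Then $\sum_\omega\omega(z)(x^{(\omega)})^\chi(\gm)$ vanishes on a translate of a semigroup generating $A_M(F)$. By linear independence of characters, each coefficient vanishes. This proves the second claim.
\end{proof}

\begin{Emp}
\begin{proof}[Proof of Proposition~\ref{P:ell}]
{\em Existence in (a).} We have $i_M\circ w=i_M$ for $w\in W(M)$ \cite{BDK}, so invariance can be arranged by averaging. By the Langlands classification and transitivity of induction, it is then enough to treat tempered $f\neq0$.

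Choose $M$ of minimal dimension with $x:=r^w_Pf\neq0$. By transitivity and Lemma~\ref{L:weak}, $x\in\Theta^t_\el(M)^{W(M)}$. Replace $f$ by $f-|W(M)|^{-1}i_M(x)$. By Lemma~\ref{L:extr} with $\mu=\nu=0$, this kills the weak Jacquet module for $M$, and does not change it for the other classes of Levi subgroups of dimension at most $\dim M$. After finitely many steps we reach zero.

\smallskip

{\em Uniqueness in (a), and (b).} Let $f=\sum_Mi_M(f_M)$, with not all $f_M$ zero. Among the pairs $(M,\nu)$ with $(f_M)_\nu\neq0$, take one with $|\nu|$ maximal and, subject to this, with $\dim M$ minimal. For $P$ as in Lemma~\ref{L:extr} we get
\[
(r_Pf)_\nu=|W(M)|\cdot(f_M)_\nu.
\]
So $f\neq0$, which proves uniqueness.

If $f$ is $\E$-stable, then so is $(f_M)_\nu$, by Lemma~\ref{L:par}. The same argument applies to all $W(M)$-conjugates of $\nu$. The inductions of these terms are $\E$-stable as well. We subtract them from $f$ and repeat.

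\smallskip

(c) By \eqref{Eq:vD}, elements of $\Theta_\ind(G)$ vanish on the elliptic set. Conversely, let $f\notin\Theta_\ind(G)$, and take $\tau$ as in Lemma~\ref{L:cusp}. For $P\neq G$, the constant term $\tau^P$ has trace zero in all irreducible representations of $M(F)$. By the density theorem (\cite{Kaz}; see \cite{HL} for arbitrary $F$), it is killed by all invariant distributions. By parabolic descent, the non-elliptic regular orbital integrals of $\tau$ vanish.

Theorem~\ref{T:int} and the Weyl integration formula now express $\langle f,\tau\rangle\neq0$ as an integral of $f$ over the elliptic set. So $f$ does not vanish there.
\end{proof}
\end{Emp}

\appendix
\section{Local integrability of characters}\label{S:int}

The following statement was used in Section~\ref{E:stable}(c) and in the proof of Proposition~\ref{P:ell}(c).

\begin{Thm}\label{T:int}
Every $f\in\Theta(G)$ is given by a locally integrable function on $G(F)$.
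\end{Thm}

In characteristic zero this is Harish-Chandra's theorem. For results in positive characteristic see \cite{AAGKS,Ts} and the references there. The proof below combines an effective form of the submersion principle of \cite{HC} with the support projections of \cite{MS}. Related effective statements appear in \cite{AGKS,Tr}.

\begin{Emp}\label{E:setup}
{\bf Setup.}
(a) Parabolic induction preserves local integrability, because the map $(k,x)\mapsto kxk^{-1}$ from $G\times P$ to $G$ is submersive outside a null set. So we may assume that $f$ is the character of an irreducible tempered representation $\pi$.

\smallskip

(b) Let $K$ be the maximal compact subgroup fixing a special vertex $o$ of the building. Let $U_\sigma^{(n)}$ be the Schneider--Stuhler subgroups attached to the facets $\sigma$, and put $K_n:=U_o^{(n)}$. Fix a large $r$, so that in particular $\pi^{K_r}\neq0$. We write $e_J$ for the operator of averaging over a compact subgroup $J$.

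\smallskip

(c) We use the following result of \cite[Section~8]{MS}; see also \cite[Sections~4, 5]{BKV}. For every $n\geq r$ there is a finite subcomplex $\C{X}_n$ of the building, contained in a ball of radius $O(n)$ around $o$, such that on $\pi$
\[
e_{K_n}=e_{K_n}u_n,\qquad\text{where }u_n:=\sum_{\sigma\subseteq\C{X}_n}(-1)^{\dim\sigma}e_{U_\sigma^{(r)}}.
\]

(d) Let $P$ be a minimal parabolic subgroup, with Cartan decomposition $G(F)=KM_0^+K$. Choose a compact open subgroup $P_0\subseteq K\cap P(F)$ with $a^{-1}P_0a\subseteq K_r$ for all $a\in M_0^+$. Then $\pi$ is spanned by the $K$-translates of its $P_0$-fixed vectors.

\smallskip

(e) Fix a compact $K$-bi-invariant subset $\Omega\subseteq G(F)$. Constants below may depend on $\pi$ and $\Omega$. Put $v(x):=\max(1,\on{val}D_G(x))$.
\end{Emp}

\begin{Lem}\label{L:sub}
Let $x\in G(\ov{F})$ be regular semisimple, and let $B\subseteq G_{\ov{F}}$ be a Borel subgroup. Then the map $G\times B\to G$, $(g,b)\mapsto gxg^{-1}b$, is smooth and surjective.
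\end{Lem}

\begin{proof}
For smoothness we need $(1-\on{Ad}y)\mathfrak{g}+\mathfrak{b}=\mathfrak{g}$ for all regular semisimple $y$. The first summand is the sum of the root spaces of the maximal torus $T\ni y$. The Borel subgroups for which the equality fails form a closed $T$-stable subset of the flag variety. It has no $T$-fixed point, so it is empty.

The image of the map is open and $B$-bi-invariant, and it contains $1$. The closure of every Bruhat cell contains $1$, so the image is $G$.
\end{proof}

\begin{Lem}\label{L:const}
There is $c$ such that, for every regular semisimple $x\in\Omega$ and every $n\geq c\,v(x)$, the generalized function $f$ is constant on $xK_n$.
\end{Lem}

\begin{proof}
Let $\mu_x$ be the image of the Haar probability measure under the map $\psi_x:K\times P_0\to G(F)$, $(k,b)\mapsto kxk^{-1}b$. We work in finitely many charts, in which $\psi$ is given by power series over $\C{O}_F$ in all variables, including $x$. Let $\mathfrak{p}\subset\C{O}_F$ be the maximal ideal, and $d:=\dim G$.

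By Lemma~\ref{L:sub} and the Nullstellensatz, a power of $D_G(x)$ lies in the ideal generated by the $d\times d$ minors of $d\psi_x$. So at each point some minor has valuation at most an integer $N=O(v(x))$.

On the ball of radius $q^{-N-1}$ around this point, freeze the variables not involved in this minor. We get a map on $y_0+(\mathfrak{p}^{N+1})^d$, with Jacobian matrix $J$ at $y_0$. The map $y\mapsto J^{-1}(\psi_x(y)-\psi_x(y_0))$ differs from $y-y_0$ by a strict contraction. So it is an isometry onto $(\mathfrak{p}^{N+1})^d$. Hence the image measure is uniform on the coset $\psi_x(y_0)+J(\mathfrak{p}^{N+1})^d$, and this coset depends only on $\psi_x$ modulo $\mathfrak{p}^{2N+1}$.

It follows that $\mu_x$ is smooth, and that $\mu_{x'}=\mu_x$ for $x'\in xK_n$ and $n\geq c\,v(x)$.

The operator $S_x:=\int_K\pi(kxk^{-1})dk$ commutes with $K$, and $S_xe_{P_0}=\pi(\mu_x)$. By Section~\ref{E:setup}(d), $S_x$ has finite rank and $S_{x'}=S_x$. If a test function $\tau$ is supported in $xK_n$, then the average of the $K$-conjugates of $\pi(\tau)$ is $(\int\tau)S_x$. So $\langle f,\tau\rangle=(\int\tau)\Tr S_x$.
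\end{proof}

\begin{Lem}\label{L:level}
There are $C,\delta>0$ such that $\on{vol}\{b\in P_0\mid v(yb)>t\}\leq Cq^{-\delta t}$ for all $y\in\Omega$ and $t\geq1$.
\end{Lem}

\begin{proof}
By the surjectivity in Lemma~\ref{L:sub}, the regular function $b\mapsto D_G(yb)$ on $P$ is non-zero for every $y$. So it has a non-zero germ at every point of $P_0$. By the Weierstrass preparation theorem, locally in $(y,b)$ it is a unit times a monic polynomial in one suitable coordinate of $b$. For a monic polynomial $g$ of degree $k$, the set $\{|g|\leq\varepsilon\}$ has measure at most $k\varepsilon^{1/k}$. We conclude by the compactness of $\Omega\times P_0$.
\end{proof}

\begin{Emp}
\begin{proof}[Proof of Theorem~\ref{T:int}]
The functions $f_n(x):=\Tr(\pi(x)e_{K_n})$ converge to $f$ as generalized functions. It suffices to show that $\sum_n\|f_{n+1}-f_n\|_{L^1(\Omega)}<\infty$.

Put $E_n:=\{x\in\Omega\mid v(x)>n/c\}$, with $c$ as in Lemma~\ref{L:const}. Then $f_n=f_{n+1}$ on $\Omega\smallsetminus E_n$. The set $E_n$ is stable under conjugation by $K$. After enlarging $c$, it is also a union of $K_n$-cosets for all large $n$. So for $m\in\{n,n+1\}$, Section~\ref{E:setup}(c) gives
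\[
\int_{E_n}|f_m(x)|dx\leq\int_{E_n}|\Tr(\pi(x)u_m)|dx.
\]

Let $\Xi$ be Harish-Chandra's function. Every facet has the form $g\sigma_0$, with $\sigma_0$ a face of a fixed chamber. The corresponding term of $\Tr(\pi(x)u_m)$ is a fixed finite sum of matrix coefficients of $\pi$, evaluated at $g^{-1}xg$. Since $\pi$ is tempered,
\[
|\Tr(\pi(x)u_m)|\ll\int_{G_m}\Xi(g^{-1}xg)dg,
\]
where $G_m\subseteq G(F)$ is a set of elements of logarithmic height $O(m)$.

Let $g\in KaK$ with $a\in M_0^+$. The function $y\mapsto\Xi(a^{-1}ya)$ is right $P_0$-invariant. So Lemma~\ref{L:level} gives
\begin{align*}
\int_{E_n}\Xi(g^{-1}xg)dx&=\int_\Omega\Xi(a^{-1}ya)\on{vol}\{b\in P_0\mid yb\in E_n\}\,dy\\
&\ll q^{-\delta n/c}\int_\Omega\Xi(a^{-1}ya)dy\ll q^{-\delta n/c}\,\Xi(g)^2.
\end{align*}
In the last step we used the identities $\int_K\Xi(xky)dk=\Xi(x)\Xi(y)$ and $\Xi(a^{-1})=\Xi(a)$. Finally, $\int_{G_m}\Xi(g)^2dg$ grows polynomially in $m$. These properties of $\Xi$ are proven in \cite[Section~II.1]{Wa}.

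Hence $\|f_{n+1}-f_n\|_{L^1(\Omega)}\ll n^{O(1)}q^{-\delta n/c}$, and the series converges.
\end{proof}
\end{Emp}

\end{document}
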